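\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\newcommand{\G}{\Gamma}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\ep}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{note}[theorem]{Note}

\begin{document}
\title{Distance-regular graphs with classical parameters\\ and large diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
Let $\G$ be a distance-regular graph with classical parameters $(D,b,\alpha,\beta)$, where $b\ge2$, $\alpha\ne0$, and $D$ exceeds an absolute constant. We prove that $b$ is a prime power and that one of the following holds:
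(i) $\G$ is a Grassmann graph or a bilinear forms graph;
(ii) $\G$ has the intersection array of a half dual polar graph;
(iii), (iv) $\G$ has the parameters of an alternating forms graph or a twisted Grassmann graph, apart from a possible error of lower order in $\beta$.
It follows that every bilinear forms graph of large diameter is determined by its intersection array.
\end{abstract}

\section{Introduction}

This paper concerns the problem of Bannai and Ito \cite{BI} to classify the $Q$-polynomial distance-regular graphs of large diameter. Criteria such as that of Juri\v si\'c, Terwilliger and \v Zitnik \cite{JTZ} decide whether a given graph is $Q$-polynomial. Here we ask which graphs occur. We begin with some background.

Write $[i]=1+b+\cdots+b^{i-1}$. A distance-regular graph of diameter $D$ has {\it classical parameters} $(D,b,\alpha,\beta)$ whenever
$$b_i=([D]-[i])(\beta-\alpha[i]),\qquad c_i=[i](1+\alpha[i-1]).$$
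Such a graph is $Q$-polynomial, and for $D\ge3$ the number $b$ is an integer other than $0,-1$ \cite[Proposition 6.2.1, Corollary 8.4.2]{BCN}. The graphs with $b=1$ are classified \cite[Theorem 6.1.1]{BCN}, and for $b<-1$ see \cite{W,ADDM}. The known families of unbounded diameter with $b\ge2$ and $\alpha\ne0$ have the following parameters, where $q$ is a prime power, $e\ge D$ and $m=2D\pm1$.
$$
\begin{array}{l|ccc}
 &b&\alpha&\beta\\ \hline
\text{Grassmann (twisted Grassmann for $e=D+1$)}&q&q&q[e]\\
\text{bilinear forms}&q&q-1&q^e-1\\
\text{half dual polar}&q^2&q^2+q&q+q^2+\cdots+q^m\\
\text{alternating forms}&q^2&q^2-1&q^m-1
\end{array}
$$

Metsch \cite{M2} showed that a graph with $b\geq 2$, $\alpha\ne0$ and $\beta$ very large is a Grassmann or bilinear forms graph. Lv and Koolen \cite{LK1} proved this for $\beta\ge C(\alpha,b)[D]$. These arguments place each edge in a unique dominant clique, which is impossible for the last two rows of the table. For the remaining range of $\beta$ there are upper bounds on $\alpha$ and a coarse description of the local graphs \cite{KGLY}. There are also uniqueness theorems for particular arrays \cite{M1,GK2,GK3,KLG}. The theorem below covers all values of $\beta$.

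\begin{theorem}\label{main}
There exist absolute constants $D_0,K$ with the following property. Let $\G$ be a distance-regular graph with classical parameters $(D,b,\alpha,\beta)$, where $b\ge2$, $\alpha\ne0$ and $D\ge D_0$. Then $b$ is a prime power, and at least one of the following holds.
\begin{itemize}\itemsep0pt
\item[\rm(i)] $\G$ is a Grassmann graph or a bilinear forms graph.
\item[\rm(ii)] $b=q^2$ and $\G$ has the intersection array of a half dual polar graph over $\mathbb F_q$.
\item[\rm(iii)] $b=q^2$, $\alpha=b-1$ and $|\beta-q^m|\le b^K$, where $q$ is an integer and $m=2D\pm1$.
\item[\rm(iv)] $\alpha=b$ and $|\beta-b[D+1]|\le b^{K+D/2}$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{bil}
For every prime power $q$ and all $e\ge D\ge D_0$, the graph of bilinear $D\times e$ forms over $\mathbb F_q$ is determined by its intersection array.
\end{corollary}

After work of Huang \cite{H} and Cuypers \cite{Cu}, Metsch \cite{M2} obtained this conclusion for $e\ge D+3$ ($e\ge D+4$ if $q=2$). Gavrilyuk and Koolen \cite{GK2} obtained it for $q=2$, $e=D$.

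The proof applies Terwilliger's balanced set condition to the centroids of large cliques. We show that for almost all pairs of vertices at distance 2, the large cliques between them form a projective 3-space. From this we deduce that large cliques have essentially only two sizes, and then we determine how they fit together. Section \ref{rem} describes what the theorem leaves open.

\section{Preliminaries}

We use the notation of \cite{BCN}. Throughout, $\G$ satisfies the hypotheses of Theorem \ref{main} and has vertex set $X$ and distance $\partial$. Put
$$r=[D],\quad \gamma=\alpha r,\quad S=\beta+\gamma,\quad \tau=\min(\beta,\gamma)/S,\quad \phi=1+\alpha,\quad \phi_2=1+\alpha(b+1).$$
Then $k=\beta r$, $\ \alpha k=S^2\tau(1-\tau)$, $\ a_1=S-\alpha-1$, $\ c_2=(b+1)\phi$ and $c_3=[3]\phi_2$.

\medskip\noindent{\bf Convention.} We write $f=O(g)$, or $g\gg f$, if $|f|\le b^Kg$ for some absolute constant $K$. We abbreviate $O(r^{-1/4})$ to $o(1)$. Since $r\ge b^{D-1}$, such a quantity is smaller than any fixed power of $1/b$ when $D_0$ is large. For numbers, $f\approx g$ means $f-g=O(1/r)$. For vectors it means $\|f-g\|^2=O(1/r)$. We use the relation for vectors only to compare inner products that lie within $O(1/r)$ of $b^{-6}\mathbb Z$, so no accuracy is lost.
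\medskip

The integrality of $c_2$ and positivity of $c_3$ give $\alpha\ge1/(b+1)$. Reducing $c_3c_4=c_2p^4_{22}$ modulo $c_2$ shows that $c_2$ divides $b^2(b+1)^2(b^2+1)[3]$, so $\alpha=O(1)$. From $b_{D-1}>0$ we get $\beta\gg r$. By \cite[Theorem 1]{LK1}, either Theorem \ref{main}(i) holds or $\beta/r$ is bounded by a fixed polynomial in $\alpha,b$. So {\it we assume from now on that $\beta=O(r)$.}

For $i\le6$ we now have $c_i=O(1)$, $a_i=[i]S+O(1)$ and $b_i=k+O(r)$. If $1\le\partial(x,y)=h\le4$, then $O(r^{4-h})$ vertices are within distance 2 of both $x$ and $y$. The identity $c_2b_1+a_2^2+b_2c_3=k+a_1a_2+c_2p^2_{22}$ gives
\begin{equation}\label{p22}
\phi\,p^2_{22}=k(\phi+b+\alpha[3])+bS^2+O(r).
\end{equation}

We need the following known results.

\begin{itemize}\itemsep2pt
\item[(K1)] There are unit vectors $\hat x$ $(x\in X)$ with $\ip{\hat x}{\hat y}=b^{-\partial(x,y)}$ such that, for $\partial(x,y)=h\ge1$,
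$$\sum_{z\in\G(x)\cap\G_j(y)}\hat z-\sum_{z\in\G(y)\cap\G_j(x)}\hat z=p^h_{1j}\,\frac{b^{-1}-b^{-j}}{1-b^{-h}}\,(\hat x-\hat y).$$
Indeed, the $Q$-polynomial eigenvalue $\theta_1=b_1/b-1$ has cosines $\lambda b^{-i}-(\lambda-1)$ with $\lambda>1$ \cite[Corollary 8.4.2]{BCN}. Append a constant coordinate to its representation and rescale. The equation is then the balanced set condition \cite[Theorem 3.3]{T}.

\item[(K2)] No local graph has an eigenvalue strictly between $-1$ and $\min(\beta,\gamma)-\alpha-1$. This follows from the Terwilliger polynomial \cite[Theorem 4.2, Proposition 4.3]{GK1}.

\item[(K3)] A clique has at most $\beta+1$ vertices. In case of equality it is called {\it Delsarte}, and a vertex at distance $i$ from it has exactly $1+\alpha[i]$ nearest vertices in it \cite[Section 2]{LK1}.

\item[(K4)] By \cite[Theorem 8.4.3]{BCN}, the multiplicity of $\theta_1$ is
$$m_1=\frac{bk(1+\alpha[D-2]+b^{D-2}\beta)}{(\beta-\alpha+b)(1+\alpha[D-1])}.$$

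\item[(K5)] If $\alpha=b$ and some set of Delsarte cliques contains each edge exactly once, then $\G$ is a Grassmann graph \cite{RS}, \cite[Theorem 6]{LK2}.

\item[(K6)] In a partial linear space, a {\it subspace} is a connected set of points that contains each line meeting it twice, and all common neighbours of any two of its points at distance 2. Its dimension is one less than the least size of a connected generating set. A {\it $d$-net} is a connected partial linear space of dimension $d$ in which the planes are nets, any two subspaces have connected intersection, and two planes in a 3-dimensional subspace never meet in exactly one point. For $d\ge3$, the collinearity graph of a finite $d$-net is a bilinear forms graph \cite{Sp}.
\end{itemize}

\section{Large cliques}

A vertex outside a maximal clique $C$ has at most $c_2$ neighbours in $C$. Put
$$s_C=|C|-1,\qquad \sigma_C=s_C/S,\qquad \ep_C=\frac{(\beta-s_C)(s_C-\gamma)}k=\frac{s_C(S-s_C)}k-\alpha .$$
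We call $\sigma_C$ the {\it weight} of $C$. The total weight of a set $\mathcal A$ of cliques is written $\sigma(\mathcal A)$.

\begin{lemma}\label{gap}
Every maximal clique $C$ satisfies $s_C=O(1)$ or $s_C\ge\min(\beta,\gamma)-O(1)$.
\end{lemma}
\begin{proof}
Let $x\in C$, let $B$ be $I$ plus the adjacency matrix of $\G(x)$, and let $\chi$ be the characteristic vector of $C\setminus\{x\}$. Put $\mu=\min(\beta,\gamma)-\alpha$. By (K2),
$\mu s_C^2=\mu\chi^TB\chi\le\|B\chi\|^2\le s_C^3+c_2a_1s_C$. Thus $s_C(\mu-s_C)\le c_2a_1$.
\end{proof}

Cliques of the second kind are called {\it large}. For these, $\sigma_C\gg1$ and $1-\sigma_C\gg1$ by (K3). An {\it object} is a vertex or a large clique. For objects $A,B$, let $\partial(A,B)$ be the {\it largest} distance between a vertex of $A$ and a vertex of $B$. Let $\hat A$ be the average of $\hat x$ over $x\in A$, and put $\G_i(A)=\{u\in X:\partial(u,A)=i\}$.

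For a large clique $C$ and $u\in\G_i(C)$ with $i\ge2$, let $n(u,C)=|C\cap\G_{i-1}(u)|$. Then $0\le n(u,C)\le c_i$. Applying this bound once or twice gives
$$\ip{\hat A}{\hat B}\approx b^{-\partial(A,B)}\qquad(\partial(A,B)\le6).$$
Large cliques $P,Q$ are {\it close} if $\partial(P,Q)=2$. For example, distinct intersecting ones are close. Let $\cC(x,A)$ be the set of large cliques $C\ni x$ with $\partial(C,A)=\partial(x,A)$. If $xy$ is an edge, then $\cC(x,y)$ consists of the large cliques containing it.

\begin{lemma}\label{cover}
Let $1\le\partial(x,A)=h\le3$. Then $\cC(x,A)$ has $O(1)$ members, and they cover all but $O(1)$ vertices of $U=\{z\in\G(x):\partial(z,A)\le h\}$.
\end{lemma}
\begin{proof}
As $z$ runs over a coclique in $U$, the vectors $\hat z-\hat x/b$ are orthogonal and have inner product $\gg1$ with $\hat A$. By Bessel's inequality a maximum coclique has size $O(1)$. Only $O(1)$ vertices are adjacent to two of its members. The vertices of $U$ adjacent to just one given member form a clique. So $U$ is a union of $O(1)$ cliques. Extend these to maximal cliques through $x$ and apply Lemma \ref{gap}. A large clique through $x$ with more than $c_{h+1}$ vertices in $U$ belongs to $\cC(x,A)$.
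\end{proof}

For $x,y,u$ mutually at distance 2, put $\omega(x,y,u)=\sigma(\cC(x,y)\cap\cC(x,u))$.

\begin{lemma}\label{wt}
Let $C$ be a large clique.
\begin{itemize}\itemsep0pt
\item[\rm(i)] If $\partial(x,y)=h\in\{1,2,3\}$, then $\sigma(\cC(x,y))\approx[h]$.
\item[\rm(ii)] If $\partial(y,C)=h\in\{2,3\}$, then $\sigma(\cC(y,C))\approx[h-1]+b^{h-1}\sigma_C$.
\item[\rm(iii)] Up to $O(1/r)$, $\omega$ is symmetric in its three arguments.
\item[\rm(iv)] If $w\in\G_3(C)$, then $|\G(w)\cap\G_2(C)|\approx b\,n(w,C)+\phi_2$.
\end{itemize}
\end{lemma}
\begin{proof}
Part (i) follows from Lemma \ref{cover} and the value of $a_h$. By (K1) with $j=h$,
$$\sum_{P\in\cC(x,y)}\sigma_P\hat P-\sum_{Q\in\cC(y,x)}\sigma_Q\hat Q=[h-1](\hat x-\hat y)$$
up to a vector of norm $O(1/r)$. The inner product with $\hat u$ gives (iii). For (ii), choose $x\in C\cap\G_h(y)$ and take the inner product with $\hat C$:
$$\frac{[h]+(b-1)\sigma_C}{b^2}-\frac{[h]+(b-1)\sigma(\cC(y,C))}{b^{h+1}}\approx[h-1](b^{-1}-b^{-h}).$$
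For (iv), choose $x\in C\cap\G_3(w)$ and apply (K1) to $x,w$ with $j=2$. If $N$ is the required number, the inner product with $\hat C$ gives $c_3+b\,n(w,C)-N\approx b(b+1)\phi_2$.
\end{proof}

By (i), the number of large cliques through a vertex is $O(r)$ and $\gg r$.

\begin{lemma}\label{var}
Let $C$ be a large clique, $s=s_C$ and $z\in\G_2(C)$. Write $n(\cdot)=n(\cdot,C)$.
\begin{itemize}\itemsep0pt
\item[\rm(i)] $|\G_2(C)|=sk/\phi+O(r^2)$, and the mean of $(n-\phi)^2$ on $\G_2(C)$ is $\approx\phi\,\ep_C$.
\item[\rm(ii)] There are $k(b\,n(z)+\phi_2)+b^2s(S-s)+O(r)$ walks $z\sim w\sim u$ with $w\in\G_3(C)$ and $u\in\G_2(C)$.
\item[\rm(iii)] $\phi\,|\G_2(z)\cap\G_2(C)|=k(n(z)+\alpha)+bSs+O(r)$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) By Lemmas \ref{cover} and \ref{wt}, $z$ has $S+bs+O(1)$ neighbours $w\in\G_2(C)$. Counting 2-walks from $z$ to $C$ gives $\sum_wn(w)=n(z)(S-s)+sc_2+O(1)$. Summing over $z$ shows that $n$ has mean $\approx\phi$. Now use $\sum n=(s+1)(k-s)$ and $\sum n(n-1)=(s+1)s(a_1-s+1)$.

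(ii) The set $W=\G(z)\cap\G_3(C)$ has size $k+O(r)$. A vertex of $C$ is at distance 2 from all of $W$ if it is adjacent to $z$. Otherwise it is at distance 2 from $a_2-S-bs+O(1)$ vertices of $W$. So $\sum_{w\in W}n(w)=kn(z)+bs(S-s)+O(r)$. Apply Lemma \ref{wt}(iv).

(iii) Count the 2-walks from $z$ to $\G_2(C)$ by their middle vertex and by their end:
$$kn(z)+(S+bs)^2+k(b\,n(z)+\phi_2)+b^2s(S-s)=k+S(S+bs)+c_2|\G_2(z)\cap\G_2(C)|+O(r).\qedhere$$
\end{proof}

Fix a vertex $x$. For distinct large cliques $T,C$ through $x$, and for $v\in\G(x)\setminus C$, define
\begin{gather*}
L(T,C)=|T\cap C|-1,\qquad Y(T,C)=\G_2(x)\cap\G_2(T)\cap\G_2(C),\\
F(T,C)=kL(T,C)+bs_Ts_C-\phi|Y(T,C)|,\qquad G(v,C)=\sum_{T\in\cC(x,v)}F(T,C).
\end{gather*}

\begin{lemma}\label{pair}
Write $Y=Y(T,C)$.
\begin{itemize}\itemsep0pt
\item[\rm(i)] $\sum_{u\in Y}n(u,T)=kL(T,C)+bs_Ts_C+O(r)$. In particular $|Y|\gg r^2$.
\item[\rm(ii)] All but $O(r^{3/2})$ vertices $y\in Y$ satisfy $|Y\cap\G_2(y)|\ge2r^{3/2}$.
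\item[\rm(iii)] For each $v\in\G(x)$ we have $\sum_C|G(v,C)|=O(r^2)$.
\item[\rm(iv)] If the sets $Y(T,C)$, $T\in\cC(x,v)$, meet pairwise in $O(r)$ vertices, then $G(v,C)\ge-O(r)$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) A vertex of $T\setminus\{x\}$ has $b_1$ neighbours in $Y$ if it lies in $C$, and $(S+bs_C)-a_1+O(1)$ otherwise.

(ii) The vectors $\hat x$, $\hat T-\hat x/b$, $\hat C-\hat x/b$ are approximately orthogonal. All $\hat u$ with $u\in Y$ have approximately the same projection on their span. Its squared norm is $\approx(2b-1)/b^4$, which exceeds $b^{-3}$. The average of $m$ vectors $\hat u$ at mutual distances at least 3 has squared norm at most $1/m+b^{-3}$. So the graph on $Y$ that joins vertices within distance 2 has independence number $O(1)$. Hence only $O(r^{3/2})$ of its vertices have degree below $3r^{3/2}$. Finally, $|Y\cap\G(y)|\le a_2$.

(iii) Removing $\G(x)$ from the set in Lemma \ref{var}(iii) gives
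\begin{equation}\label{G}
\phi\,|\G_2(x)\cap\G_2(v)\cap\G_2(C)|=k(n(v,C)-1)+bSs_C+O(r).
\end{equation}
The sets $\G_2(T)$, $T\in\cC(x,v)$, overlap in $O(r^2)$ vertices. Their sizes sum to $Sk/\phi+O(r^2)=p^1_{22}+O(r^2)$. So they partition $\G_2(x)\cap\G_2(v)$ up to $O(r^2)$ vertices. Each vertex of $\G_2(x)$ lies in $\G_2(C)$ for only $O(1)$ cliques $C\ni x$. Also $n(v,C)-1=\sum_TL(T,C)$ for all but $O(1)$ cliques $C$, by Lemma \ref{cover}. Now (\ref{G}) gives the claim.

(iv) Suppose that $e$ neighbours of $v$ in $C$ lie in no $T\in\cC(x,v)$. Then $n(v,C)-1\le e+\sum_TL(T,C)$. The neighbours of these $e$ vertices supply $ek+O(r)$ elements of the set in (\ref{G}) that lie in no $Y(T,C)$. So $G(v,C)\ge(\phi-1)ek-O(r)$.
\end{proof}

For $\partial(x,y)=2$ put $E(x,y)=\sum_{C\in\cC(x,y)}\sigma_C\ep_C$.

\begin{lemma}\label{id}
Let $\partial(x,y)=2$, and let $u$ run over $\G_2(x)\cap\G_2(y)$. Up to $O(r)$,
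\begin{align}
\sum_u(\omega(x,y,u)-1)&=\frac{bS^2}\phi\Bigl(\sum_{C\in\cC(x,y)}\sigma_C^2-1-(b-1)\tau(1-\tau)\Bigr),\label{mass}\\
\sum_u(\omega(x,y,u)-1)\,|\G(y)\cap\G(u)\cap\G_3(x)|&=k\bigl(b^2E(x,y)-bE(y,x)\bigr).\label{E}
\end{align}
\end{lemma}
\begin{proof}
By Lemma \ref{wt}(i), $\sum_C\sigma_Cn(y,C)\approx c_2$. So (\ref{mass}) follows from (\ref{p22}) and Lemma \ref{var}(iii).

There are $b_2c_3$ walks $y\sim w\sim z$ with $w\in\G_3(x)$ and $z\in\G_2(x)$. Up to $O(r)$, $k$ of them have $z=y$, and $s_T(S-s_T)=k(\alpha+\ep_T)$ have $z\in T\setminus\{y\}$, for each $T\in\cC(y,x)$. So the number with $z\in\G_2(y)$ is
$$k\Bigl(c_3-1-\sum_{T\in\cC(y,x)}(\alpha+\ep_T)\Bigr)+O(r).$$
Let $C\in\cC(x,y)$. By Lemma \ref{var}(ii), the number with $z\in\G_2(y)\cap\G_2(C)$ is likewise
$$k\Bigl(b\,n(y,C)+\phi_2+b^2(\alpha+\ep_C)-1-\sum_{T\in\cC(y,C)}(\alpha+\ep_T)\Bigr)+O(r).$$
Multiply the latter by $\sigma_C$, sum over $C$, and subtract the former. The cliques $C$ close to a given $T$ have total weight $\approx1+b\sigma_T$. The terms without $\ep$ cancel, since $bc_2+(b+1)^2\alpha+(b^2-b)(b+1)\alpha=c_3-1$. This gives (\ref{E}).
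\end{proof}

\section{Long lines}

Let $\ell$ be a set of $b+1$ large cliques through $x$. Put
$$\xi_\ell=\sum_{C\in\ell}\hat C-\hat x,\qquad Y(\ell)=\{u\in\G_2(x):\ell\subseteq\cC(x,u)\}.$$
Then $\|\xi_\ell\|\approx1$. For an object $A$ with $\partial(x,A)=h\in\{1,2,3\}$ we have
\begin{equation}\label{xi}
\ip{\hat A}{\xi_\ell}\approx\bigl(1+(b-1)\,|\ell\cap\cC(x,A)|\bigr)\,b^{-h-1}.
\end{equation}

\begin{lemma}\label{avg}
For each such $A$, all but $O(r)$ vertices $u\in Y(\ell)$ satisfy $\ip{\hat A}{\xi_\ell}\approx b^{1-\partial(u,A)}$.
\end{lemma}
\begin{proof}
For nonadjacent $u,u'\in Y(\ell)$, the vectors $\hat u-\xi_\ell/b$ and $\hat u'-\xi_\ell/b$ have inner product at most $O(1/r)$. Suppose that a coclique of size $m$ in $Y(\ell)$ lies at constant distance $i$ from $A$. Averaging over it gives $|b^{-i}-\ip{\hat A}{\xi_\ell}/b|\le m^{-1/2}+o(1)$. So cocliques of exceptional vertices have size $O(1)$. The degrees in $Y(\ell)$ are at most $a_2$.
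\end{proof}

Fix $M=O(1)$ larger than the implied constant in Lemma \ref{avg}. Call $\ell$ a {\it long line at $x$} if $|Y(\ell)|>Mr$. Call an edge {\it long} if it lies in at least $b+1$ large cliques. Put $\sigma_0=1/(b+1)$.

\begin{lemma}\label{long}
Let $\ell$ be a long line at $x$, and let $T,C\in\ell$ be distinct.
\begin{itemize}\itemsep0pt
\item[\rm(i)] In {\rm(\ref{xi})} we have $|\ell\cap\cC(x,A)|\in\{0,1,b+1\}$. In particular $Y(\ell)=Y(T,C)$.
\item[\rm(ii)] If $P\notin\ell$ is a large clique through $x$, then $|Y(\ell)\cap\G_2(P)|=O(r)$. So $T,C$ determine $\ell$.
\item[\rm(iii)] $\sigma_T\approx\sigma_C$.
\item[\rm(iv)] If $xv$ is a long edge, then $\cC(x,v)$ is a long line. If it is $\ell$, then $\xi_\ell\approx\hat v$, $\sigma_C\approx\sigma_0$ and $F(T,C)=k\ep_C+O(r)$.
\item[\rm(v)] If $\ell$ does not arise as in {\rm(iv)}, then $L(T,C)=0$ and $(b+1)F(T,C)=-\delta(\ell)+O(r)$. Here $\delta(\ell)$ is the number of walks $x\sim w\sim u$ with $u\in Y(\ell)$ and $w\notin\bigcup\ell$.
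\end{itemize}
\end{lemma}
\begin{proof}
By Lemma \ref{avg} the right side of (\ref{xi}) is a power of $b$, which gives (i). Taking $A=P$ gives (ii). By (i), a vertex $v\ne x$ of $T\cap C$ lies in all members of $\ell$, and then $\hat v\approx\xi_\ell$. So $L(T,C)\in\{0,1\}$ is independent of $T,C$, and (iii) follows from Lemma \ref{pair}(i).

Let $\ell$ be any set of $b+1$ large cliques through an edge $xv$. Then (\ref{xi}) shows that $\xi_\ell\approx\hat v$, that no further large clique contains $xv$, and that $Y(\ell)=\G(v)\cap\G_2(x)$. This gives (iv), since $b\sigma_0=1-\sigma_0$. In (v), $\delta(\ell)=c_2|Y(\ell)|-\sum_{T\in\ell}\sum_{u\in Y(\ell)}n(u,T)$, and Lemma \ref{pair}(i) applies.
\end{proof}

\begin{lemma}\label{light}
Let $\partial(x,y)=2$. For all but $O(r)$ vertices $u\in\G_2(x)\cap\G_2(y)$, the set $\ell=\cC(x,y)\cap\cC(x,u)$ has weight at most $1+O(1/r)$ or is a long line.
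\end{lemma}
\begin{proof}
Consider the large cliques $Q$ with $\partial(x,Q)=2$ and $\partial(y,Q)=3$ that are close to two members $T,C$ of $\cC(x,y)$. Each has $\gg r$ vertices in $Y(T,C)$, a set of size $O(r^2)$. So there are $O(r)$ of them. Each has $O(1)$ vertices in $\G_2(y)$, and we discard these vertices.

For a remaining $u$, put $m=|\ell|$ and $\omega=\sigma(\ell)$. Each member of $\cC(u,x)\setminus\cC(u,y)$ is close to at most one member of $\ell$. By Lemma \ref{wt},
$$m+b\omega\approx\sum_{T\in\ell}\sigma(\cC(u,T))\le m\omega+(b+1-\omega)+O(1/r).$$
Thus $(b+1-m)(\omega-1)\le O(1/r)$. By Lemma \ref{long}(ii) and the definition of a long line, only $O(r)$ vertices $u$ have $m\ge b+1$ without $\ell$ being a long line.
\end{proof}

Call a long line $\ell$ {\it heavy} if $\sigma(\ell)>1+M'/r$. Here $M'=O(1)$ is taken large compared with the implied constants above. Its {\it quad} is
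$$\Pi=Y(\ell)\cup\textstyle\bigcup\ell=\{u\in X:\ip{\hat u}{\xi_\ell}\approx1/b\}.$$

\begin{lemma}\label{quad}
Let $\ell$ be a heavy line at $x$. At each $u\in\Pi$ there is a unique long line $\ell_u$ with $\xi_{\ell_u}\approx\xi_\ell$. Moreover $\sigma(\ell_u)\approx\sigma(\ell)$ and $\delta(\ell_u)=\delta(\ell)+O(r)$.
\end{lemma}
\begin{proof}
First let $u\in Y(\ell)$. Choose $u'\in Y(\ell)$ outside the $O(r)$ exceptions in Lemmas \ref{avg}, \ref{long}(ii) and \ref{light}. Then $\partial(u,u')=2$ and $\cC(x,u)\cap\cC(x,u')=\ell$. The set $\ell_u=\cC(u,x)\cap\cC(u,u')$ has weight $\approx\sigma(\ell)$, so it is a long line. Its members $Q$ satisfy $\ip{\hat Q}{\xi_\ell}\approx1/b$ by Lemma \ref{avg}. Hence $\ip{\xi_{\ell_u}}{\xi_\ell}\approx1$.

Any other vertex of $\Pi$ lies in $Y(\ell_u)$ for some $u\in Y(\ell)$, so we repeat the argument once. Uniqueness follows from (\ref{xi}), and the last claim from Lemma \ref{long}(v).
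\end{proof}

The members of the $\ell_u$ are the {\it blocks} of $\Pi$. By (\ref{xi}), blocks are contained in $\Pi$, and adjacent vertices of $\Pi$ lie in exactly one block. Nonadjacent $u,u'\in\Pi$ satisfy $u'\in Y(\ell_u)$. The following also comes from (\ref{xi}).
\begin{itemize}
\item[$(*)$] Let $\partial(x,y)=2$, and let $\lambda,\lambda'$ be long lines at $x,y$ with $\xi_\lambda\approx\xi_{\lambda'}$. Then each member of $\lambda$ is close to all of $\lambda'$, and each other member of $\cC(x,y)$ is close to exactly one member of $\lambda'$.
\end{itemize}
Two heavy lines in $\cC(x,y)$ are disjoint. Otherwise, by $(*)$ and Lemma \ref{long}(i), some $Q\in\cC(y,x)$ of weight $\sigma$ would be close to $2b+1$ members of $\cC(x,y)$ of weight $\approx\sigma$. Lemma \ref{wt}(ii) would then give $(b+1)\sigma\le1+O(1/r)$.

\section{The size of a large clique}

In a {\it generalized} projective space, lines with two points are allowed. Such a space is a direct sum of irreducible ones. By the Veblen--Young theorem, a finite irreducible one of dimension at least 3 is defined over a field.

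\begin{proposition}\label{gen}
For all but a fraction $O(r^{-1/2})$ of the pairs $x,y$ at distance $2$, the following statements hold, and they also hold with $x,y$ interchanged.
\begin{itemize}\itemsep0pt
\item[\rm(i)] $\cC(x,y)$ is the point set of a generalized projective $3$-space, and $Q\mapsto\cC(x,Q)$ is a bijection from $\cC(y,x)$ onto its planes. Each line has weight $\approx1$ or has $b+1$ points.
\item[\rm(ii)] Every long line in $\cC(x,y)$ is a line. The sets $\cC(x,v)$, $v\in\G(x)\cap\G(y)$, are distinct lines, and the planes on $\cC(x,v)$ correspond to $\cC(y,v)$.
\item[\rm(iii)] $|G(v,C)|\le r^{3/2}$ for all such $v$ and all $C\in\cC(x,y)\setminus\cC(x,v)$.
\end{itemize}
\end{proposition}
\begin{proof}
Call the members of $\cC(x,y)$ points and those of $\cC(y,x)$ planes, with closeness as incidence. For $u\in\G_2(x)\cap\G_2(y)$ put $\ell=\cC(x,y)\cap\cC(x,u)$ and $\ell'=\cC(y,x)\cap\cC(y,u)$. Call $u$ {\it regular} if the following conditions and their duals hold:
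\begin{itemize}\itemsep0pt
\item[(a)] each plane in $\ell'$ contains $\ell$;
\item[(b)] each other plane contains exactly one point of $\ell$.
\end{itemize}
We show that there are $O(r^5|X|)$ irregular triples $(x,y,u)$. If a point $P$ and a plane $Q$ are not incident, then $|\G_2(P)\cap\G_2(Q)|=O(r)$. This deals with (a).

For (b), fix $x$ and one of the $O(r^3)$ large cliques $Q$ with $\partial(x,Q)=2$. Counting 2-walks from $x$ to $\G_3(Q)$ by Lemma \ref{wt}(ii) gives
$$c_2|\G_2(x)\cap\G_3(Q)|=k(S+bs_Q)+k((b+1)S+b^2s_Q)-kS+O(r^2).$$
By Lemma \ref{var}(i) the right side is $c_2\sum_{P\in\cC(x,Q)}|\G_2(P)|+O(r^2)$. No vertex of such a $\G_2(P)$ is at distance 4 from $Q$, since $|P|>p^4_{22}$. So the sets $\G_2(P)$ partition $\G_2(x)\cap\G_3(Q)$ up to $O(r^2)$ vertices $u$. For each such $u$ there are $O(1)$ choices of $y\in Q\cap\G_2(u)$. This proves the count.

Discard the pairs $x,y$ with more than $r^{3/2}$ irregular $u$. Also discard those that are exceptional in Lemma \ref{pair}(ii) for two points or two planes. Define the lines to be the sets $\ell$ for regular $u$. No plane contains all points, since $1+b\sigma_Q<b+1$, and dually. So $|\ell|,|\ell'|\ge2$.

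Any two points lie on a line $\ell$, and then $\ell'$ is the set of planes containing both. The dual statement holds too. Thus two points lie on a unique line, two planes meet in a line, and a line and a point lie in a plane. Two lines in a plane meet, because a second plane through one of them meets the other. So we have a generalized projective 3-space. The inequality in the proof of Lemma \ref{light}, applied with the roles of $y$ and $u$ exchanged, is now an equality. So $(b+1-|\ell|)(\sigma(\ell)-1)\approx0$, which proves (i).

A long line in $\cC(x,y)$ equals $\ell$ for $\gg r^2$ vertices $u$, and one of these is regular. Similarly $(\ell,\ell')=(\cC(x,v),\cC(y,v))$ for all but $O(r)$ neighbours $u$ of $v$. For fixed $x$, only $O(r^2)$ pairs of neighbours share two large cliques with $x$, and each pair has $O(r)$ common neighbours $y$. Discarding these $y$ gives (ii). Each pair $(v,C)$ occurs in (iii) for $O(r)$ vertices $y$, so (iii) follows from Lemma \ref{pair}(iii).
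\end{proof}

Call these pairs {\it generic}.

\begin{lemma}\label{int}
$\alpha$ is an integer.
\end{lemma}
\begin{proof}
We have $(b+1)\phi\in\mathbb Z$. So by Lemma \ref{var}(i) it suffices to find one large clique with $\ep_C\le O(r^{-1/2})$.

Suppose first that for each generic pair $x,y$, each heavy line in $\cC(x,y)$ covers $\G(x)\cap\G(y)$. Sum (\ref{E}) over all $x,y$ and group the terms by the pair $y,u$. A vertex of $\G_3(x)$ lies in no member of $\cC(y,x)$. So by Lemma \ref{light} a generic pair contributes at most $O(r)$, while any pair contributes $O(r^2)$. Hence the mean of $E$ is at most $O(r^{-1/2})$, as required.

Otherwise there are a generic pair $x,y$, a heavy line $\ell\subseteq\cC(x,y)$, and a common neighbour $w$ such that $\lambda=\cC(x,w)$ is disjoint from $\ell$. The $b+1$ planes on $\ell$ are those of $\ell_y$, so $|\lambda|=b+1$. Likewise $\lambda$ lies in $b+1$ planes. So $xw$ and $yw$ are long, and the space is $PG(3,b)$ or $\ell\oplus\lambda$.

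Suppose it is $PG(3,b)$. Then every common neighbour has long edges to $x$ and $y$, so some point $P\notin\lambda$ has weight $\approx\sigma_0$. Let $Q$ be the plane on $\lambda$ and $P$. Its $b^2$ points $R\notin\lambda$ have total weight $\approx b\sigma_0$. Each $\cC(w,R)$ contains $\lambda\cup\{Q\}$, so $\sigma_R\ge\sigma_0/b-O(1/r)$ by Lemma \ref{wt}(ii). This contradicts $\sigma_P\approx\sigma_0$.

So the space is $\ell\oplus\lambda$. Two further common neighbours $v,v^*$ give lines $\{T,C\}\ne\{T^*,C^*\}$ with $T,T^*\in\ell$ and $C,C^*\in\lambda$. If $C=C^*$, then $v,v^*$ lie in different members of $\cC(y,w)$. Interchanging $x,y$ if necessary, we may therefore assume $C\ne C^*$. If $T\ne T^*$, then
\begin{equation}\label{FG}
F(C,C^*)-F(T,T^*)=G(v^*,C)-G(v,T^*),
\end{equation}
so $k\ep_C\le O(r^{3/2})$ by Lemma \ref{long}(iv),(v). If $T=T^*$, the bounds on $G(v,\cdot)$ and $G(v^*,\cdot)$ give $F(T,R)=-k\ep_C+O(r^{3/2})$ for every $R\in\lambda$. These numbers sum to $G(w,T)$, so again $k\ep_C=O(r^{3/2})$.
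\end{proof}

\begin{lemma}\label{defect}
Every heavy line $\ell$ has $\delta(\ell)=O(r^{3/2})$. If $\G$ has no long edge, then $\delta(\ell)=O(r)$.
\end{lemma}
\begin{proof}
Let $\Pi$ be the quad of $\ell$. It has $O(r)$ blocks. For nonadjacent $z,z'\in\Pi$, call a common neighbour {\it inner} if it lies in $\Pi$ and {\it outer} otherwise. Call the pair {\it good} if, for each $T\in\ell_z$, every outer vertex lies in a member of $\cC(z',T)$, and likewise with $z,z'$ interchanged. Given $z'$ and $T$, Lemma \ref{cover} leaves $O(1)$ offending vertices, each with $O(1)$ neighbours $z\in T$. So $O(r^3)$ pairs are not good. Fix a vertex $z$ that lies in only $O(r)$ of them.

Let $z,z'$ be good, with $m\ge1$ outer vertices $w$. By $(*)$ each large clique through $wz'$ is close to just one $T\in\ell_z$, and by goodness every $T$ occurs. So $wz'$ is long, and similarly $wz$ is long. This proves the second claim.

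Put $\lambda_w=\cC(z,w)$ and $\lambda'_w=\cC(z',w)$, so that $(*)$ applies to them. An inner vertex $v$ is the intersection of blocks $T\in\ell_z$ and $T'\in\ell_{z'}$. It is adjacent to $w$, since otherwise $w\in Y(\ell_v)\subseteq\Pi$. So by (\ref{xi}) it lies in unique cliques $C\in\lambda_w$ and $C'\in\lambda'_w$. By $(*)$, $T$ and $C'$ determine each other, as do $C$ and $T'$.

Suppose that $w_1\ne w_2$ are outer. If they were adjacent, some $C'\in\lambda'_{w_1}$ would contain both. Then $\cC(z,C')$ would contain $\lambda_{w_1}\cup\lambda_{w_2}$ and a block, exceeding its weight $(2b+1)\sigma_0$. So the $\lambda_w$ are disjoint, as are the $\lambda_w'$, and comparing weights gives $m\le b$. For an inner vertex $v$, the block $T$ now determines in turn its cliques in $\lambda'_{w_1}$, $\lambda_{w_2}$ and $\ell_{z'}$. Hence $T$ determines $v$, and $c_2\le2b+1$. This contradicts Lemma \ref{int}.

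Thus $m=1$, and there are at least $2b+1$ inner vertices. By $(*)$, a member of $\cC(z,z')$ outside $\ell_z\cup\lambda_w$ contains at most one of them. Put $\rho=1-\sigma_T-\sigma_0$. These members have total weight $\approx(b+1)\rho$, and those through a given inner vertex have weight $\approx\rho$. So there are no such members.

The inner vertices therefore correspond to more than $b+1$ distinct pairs $(T,C)$. Choose two of them, $v$ and $v^*$, with $T\ne T^*$ and $C\ne C^*$. Then (\ref{FG}) holds at $z$. By Lemmas \ref{long}(ii) and \ref{pair}(iv), $G(v,T^*)\ge-O(r)$. Also $F(C,C^*)\ge-O(r)$ by Lemmas \ref{long}(iv) and \ref{var}(i). Hence
$$\delta(\ell)\le(b+1)|G(v^*,C)|+O(r).$$
This applies to at least $\delta(\ell)-O(r)$ vertices $z'$. A pair $(v^*,C)$ leaves $O(1)$ choices for $v\in C\cap\bigcup\ell_z$. It therefore leaves $O(1)$ choices for $z'$, which is the intersection of a block through $v$ and a different block through $v^*$. There are $O(r)$ possible $v^*$. Summing over $z'$ and using Lemma \ref{pair}(iii), we get $\delta(\ell)^2=O(r^3)$.
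\end{proof}

\begin{theorem}\label{size}
Every large clique has $\ep_C=O(r^{-1/2})$. If $\G$ has no long edge, then $\ep_C=O(1/r)$.
\end{theorem}
\begin{proof}
By Lemma \ref{light}, the left side of (\ref{E}) is at most $O(r+\sum\delta(\ell))$, where $\ell$ runs over the heavy lines in $\cC(y,x)$. So $bE(x,y)\le E(y,x)+O(r^{-1/2})$ for {\it all} pairs at distance 2. Interchanging $x,y$ gives $E\le O(r^{-1/2})$. Each $\ep_C$ is at least $-O(1/r)$ by Lemma \ref{var}(i), and the first claim follows. The second is proved in the same way.
\end{proof}

\section{The main result}

By Theorem \ref{size}, every large clique has weight $\tau+o(1)$ or $1-\tau+o(1)$. If $\tau<2/5$, the error is $O(r^{-1/2})$, and it is $O(1/r)$ when there is no long edge. In this case we call cliques of the first kind {\it minor} and those of the second kind {\it stars}. If $\tau\ge2/5$, we call every large clique a star. If $j$ members of $\cC(x,y)$ are of the second kind, then up to these errors the bracket in (\ref{mass}) equals
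\begin{equation}\label{j}
\tau((b+1)\tau-1)+(j-1)(1-\tau)(1-2\tau).
\end{equation}

After three lemmas we treat the three cases that make up Theorem \ref{main}.

\begin{lemma}\label{star}
Let $\tau<2/5$.
\begin{itemize}\itemsep0pt
\item[\rm(i)] Two stars through a vertex lie on a heavy line. All vertices of a star lie in equally many stars.
\item[\rm(ii)] For $\partial(x,y)=2$, the sets $\cC(x,y)$ and $\cC(y,x)$ contain the same number $j\in\{0,1,b+1\}$ of stars. We have $j=b+1$ exactly when $x,y$ lie in a quad whose blocks are stars.
\item[\rm(iii)] Let $x\sim v\sim y$. If both edges lie in stars, then $j=b+1$. If exactly one does, then $j=1$.
\end{itemize}
\end{lemma}
\begin{proof}
Two stars have total weight at least $6/5-o(1)$. So they lie on a heavy line, by Lemmas \ref{pair}(ii) and \ref{light}. For $x,v$ in a star $C$, the map $\ell\mapsto\ell_v$ is a bijection between the heavy lines containing $C$ at $x$ and at $v$. This proves (i). Three noncollinear stars in $\cC(x,y)$ would generate at least $[3]$ stars there, which is too much weight. The symmetry of $j$ follows from (\ref{mass}) and (\ref{j}). The rest follows from Lemma \ref{quad}.
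\end{proof}

\begin{lemma}\label{veblen}
Let $\cS$ be a set of large cliques of weight $1-\tau+o(1)$ through $x$. Suppose that any two lie on a long line contained in $\cS$, and that $|\cS\cap\cC(x,y)|\le b+1$ for $y\in\G_2(x)$. Then $\cS$ is a projective space of order $b$. Each plane has the form $\cS\cap\cC(x,Q)$ with $\partial(x,Q)=3$.
\end{lemma}
\begin{proof}
Take a line $\ell$ of $\cS$, a clique $R\in\cS\setminus\ell$ and $y\in Y(\ell)$. Then $\partial(y,R)=3$. By Lemma \ref{wt} there is $Q\in\cC(y,R)\setminus\cC(y,x)$. The set $\cC(x,Q)$ contains $\cC(x,y)$ and $R$, and has weight $\approx b+1+b^2\sigma_Q$. So it contains at most $b+1+b^2$ members of $\cS$. It is closed under long lines, so these members form a projective plane.
\end{proof}

\begin{lemma}\label{unif}
If $\cC(x,y)$ contains no star for a generic pair $x,y$, then it is $PG(3,q)$, where $q^2=b$ and $\tau=1/(q+1)+o(1)$.
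\end{lemma}
\begin{proof}
Since $2\tau<4/5$, no line has two points, so the space is some $PG(3,q)$. A line $\cC(x,v)$ has weight $\approx1$, and the whole space has weight $\approx b+1$. So $q^2+1=b+1$.
\end{proof}

\begin{proposition}\label{A}
If there is no star, then Theorem {\rm\ref{main}(ii)} or {\rm(iii)} holds, with $q$ a prime power.
\end{proposition}
\begin{proof}
Lemma \ref{unif} applies. No clique has weight $\approx\sigma_0$, so there is no long edge, and $\tau\approx1/(q+1)$. By Theorem \ref{size}, $n(z,C)=\phi$ for all but a fraction $O(1/r)$ of each $\G_2(C)$. So we can choose a generic pair $x,y$ for which each point and each plane is incident with exactly $\phi$ of the lines $\cC(x,v)$. In particular $\alpha\le q^2+q$.

For an average edge $xv$, all but $O(1)$ large cliques $C\ni x$ avoid $v$ and satisfy $\sum_{T\in\cC(x,v)}L(T,C)=n(v,C)-1=\alpha$. So we may also assume that one clique $C$ does this for every common neighbour $v$.

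Suppose that $\alpha=q^2$. Put $g(T)=L(T,C)-\alpha/(q+1)$, a function on $PG(3,q)$ that is nowhere zero. It sums to zero on each line $\cC(x,v)$, and hence on the whole space. Call the other lines {\it missing}. There are $q$ of them on each point and in each plane. Summing over the lines through a point $T$ shows that $g(T)$ is the mean of $g$ on the missing lines through $T$. By the maximum principle, $g$ is constant on missing lines. The missing lines of a plane meet, so they carry a common value $g_0$, and $g$ sums to $qg_0$ on the plane. Take a point on $t\ge1$ of them and sum over its pencil in the plane. This gives $2qg_0=t(q+1)g_0$, which is impossible.

So $e=\alpha-b$ is nonzero. If $e=-1$, then $\gamma=b^D-1$ and $\beta=q^{\pm1}\gamma+O(1)$, which is (iii). Assume $e\ne-1$, and let $A>B$ be the integers $\beta-e$ and $\gamma-e$. Then $A=qB+t$ with $t=O(1)$, and (K4) reads
$$\alpha m_1=(b-1)k+b(e+1)k\,\frac{A+B-b}{AB}.$$
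Since $\alpha k=(A+e)(B+e)$, the number $be(e+1)(A+B+e)(A+B-b)/(AB)$ is an integer. It is $\approx be(e+1)(q+1)^2/q$, so the two are equal. Expanding gives
$$(q+1)\bigl((q-1)t+q(e-b)\bigr)B+q(t+e)(t-b)=0.$$
Both terms vanish, because $B\gg r$. If $t=-e$, then $e=qb$, contrary to $e\le q$. So $t=b$ and $e=q$. Thus $\alpha=q^2+q$, and $\beta=q(\gamma+1)$ or $\gamma=q(\beta+1)$. This is (ii).
\end{proof}

\begin{proposition}\label{B}
If there is a long edge, then $b$ is a prime power and Theorem {\rm\ref{main}(iv)} holds.
\end{proposition}
\begin{proof}
Here $\tau=\sigma_0+O(r^{-1/2})$, and stars have weight $b\sigma_0+o(1)$. An edge that is not long lies in one star and one minor clique. We call such an edge {\it short}. By Lemma \ref{unif}, each generic pair has $j\ge1$. So some vertex lies in $\gg r$ stars, and $b$ is a prime power by Lemma \ref{veblen}. By (K3), $\beta>\gamma$, so $\beta=b\gamma+O(r^{1/2})$. It remains to prove $\alpha=b$.

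\smallskip{\it Step 1: pairs with $j=1$.} Let $v,y$ be such a pair, with stars $P\ni v$ and $C\ni y$. These stars are disjoint. Put $p=n(y,P)$ and $p'=n(v,C)$. By Lemma \ref{wt}, the set $\cC(v,y)\setminus\cC(v,C)$ is $\{P\}$ if $P,C$ are not close, and consists of $b$ minor cliques if they are. For a common neighbour $x\notin P$ the edge $vx$ is long. By (\ref{xi}), the line $\cC(v,x)$ lies in $\cC(v,C)$ if $x\in C$, and otherwise has $b$ members outside it. Hence $p+p'=c_2$ if $P,C$ are not close, and $p+p'\ge c_2-1$ if they are.

Suppose they are close. Then $b\ge3$, since for $b=2$ five minor cliques contain at most two long lines, giving $p,p'\le2$. All nonadjacent pairs in $P\times C$ have $j=1$. Counting the edges between $P$ and $C$, we see that $n(\cdot,P)$ has mean at least $(c_2-1)/2-o(1)\ge\phi+1/2-o(1)$ on $C$.

Call the pair $v,y$ {\it ordinary} if $P,C$ are not close and $p=\phi$. By Lemma \ref{var}(i) and the last paragraph, for a given $P$ only $O(r^{5/2})$ vertices $y$ occur in pairs with $j=1$ that are not ordinary.

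In an ordinary pair, $p'=b\phi$. For each of the $[3]$ minor cliques $Q\in\cC(y,v)$, the set $\cC(v,Q)$ consists of $P$ and $b+1$ minor cliques. So the $b\phi$ common neighbours in $C$ lie in distinct $Q$, and $\alpha\le b$. If $\alpha=b-1$, the long edges from $y$ to $P$ use at least $2b+1$ of the $Q$. Since $b^2+2b+1>[3]$, some common neighbour in $C$ is then adjacent to one in $P$.

\smallskip{\it Step 2: a component with many edges of both kinds.} Let $\eta_x$ be the fraction of edges at $x$ that are long. The number $(1-\eta_x+o(1))r$ of stars through $x$ is constant on each component of the graph of short edges. So there is a long edge $xv$ such that $x$ lies in $\gg r$ stars. Then $\gg r^2$ neighbours $y$ of $x$ lie in $\G_2(P)$ for some star $P\ni v$. Each $P$ accounts for $O(r)$ of them, so $v$ also lies in $\gg r$ stars.

Each star through $x$ is close to $b^2$ minor cliques that contain $v$ but not $x$, or possibly to $b^2-b$ of them if $b\ge3$. In either case there are at least $2b$. Each such minor clique is close to at most one star through $x$. The vertex $v$ lies in $(1+b\eta_v+o(1))br$ minor cliques. Hence $2(1-\eta_x)\le1+b\eta_v+o(1)$. So the component $\mathcal B$ of $x$ or of $v$ has $\gg r^2$ short edges and $\gg r^2$ long edges at each vertex.

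By Lemma \ref{star}(iii), there are $\gg|\mathcal B|r^4$ pairs $v,y$ with $v\in\mathcal B$ and $j=1$. All but $O(|\mathcal B|r^{7/2})$ of them are ordinary. In particular $\alpha\le b$.

\smallskip{\it Step 3: a count.} Assume $\alpha\le b-1$. For a long edge $vx$ with $v\in\mathcal B$, and for $y\in\G(x)\cap\G_2(v)$, put
$$t(v,x,y)=|\G(v)\cap\G(x)\cap\G(y)|-(b+1)\alpha.$$
By Theorem \ref{size},
\begin{equation}\label{t}
\sum_yt(v,x,y)\le\sum_{T\in\cC(v,x)}s_T(S-s_T)-(b+1)\alpha k+O(r)=O(r^{3/2}).
\end{equation}
Consider the value of $j$ for the pair $v,y$.
\begin{itemize}\itemsep0pt
\item If $j=b+1$, the minor cliques of $\cC(v,y)$ all contain $x$. So $x$ is adjacent to all other common neighbours, and $t=b$.
\item If $j=0$, all edges to common neighbours are long. For each of the $(b+1)^2$ cliques $Q\in\cC(y,v)$, the set $\cC(v,Q)$ has $2b+1$ members, so $n(v,Q)\le2$. Since $\sum_Qn(v,Q)=(b+1)^2\phi$, we get $\alpha=1$ and $n(v,Q)=2$ throughout. So $t\ge0$.
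\item If the pair is ordinary, then $t\ge b\phi-1-(b+1)\alpha=b-1-\alpha\ge0$. By Step 1, $t\ge1$ for some $x$.
\end{itemize}
So the sum of $t$ over all $v,x,y$ is positive and $\gg|\mathcal B|r^4$. This contradicts (\ref{t}).
\end{proof}

\begin{proposition}\label{C}
If there is a star and no long edge, then Theorem {\rm\ref{main}(i)} holds.
\end{proposition}
\begin{proof}
{\it Step 1: all pairs at distance $2$.} We claim that each $\cC(x,y)$ splits into two parts $\ell,\lambda$ of size $b+1$ with these properties:
\begin{itemize}\itemsep0pt
\item a part that contains a star is a heavy line;
\item each common neighbour lies in exactly one clique of each part;
\item each $Q\in\cC(y,x)$ is close to exactly one member of some part.
\end{itemize}
A heavy line whose members have weight $\sigma$ satisfies $\phi|Y(\ell)|=bS^2\sigma^2+O(r)$, by Lemma \ref{defect}. So by Lemma \ref{light}, the bracket in (\ref{mass}) is at most $\sum f(\sigma)+O(1/r)$. Here $f(\sigma)=\sigma^2((b+1)\sigma-1)$, and the sum runs over the heavy lines in $\cC(x,y)$, which are disjoint.

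Let $\tau<2/5$, and suppose that some edge lies in no star. It lies in at most $b$ minor cliques, so $\tau\ge1/b-o(1)$. By connectivity and Lemma \ref{star}(iii), some pair has $j=1$. By (\ref{j}) this pair has at least $1/\tau-o(1)$ heavy lines. Their total weight is at least $b+1-o(1)$, leaving no room for the star. Thus every edge lies in one star and one minor clique, and always $j=b+1$. Let $\ell$ consist of the stars and $\lambda$ of the minor cliques.

Let $\tau\ge2/5$. Every edge lies in exactly two large cliques. Now (\ref{j}) is at least $2/25$, so there is a heavy line $\ell$, say with members of weight $\sigma$. By $(*)$ and Lemma \ref{wt}(ii), the remaining set $\lambda$ consists of $b+1$ cliques of weight $\approx1-\sigma$. The bracket in (\ref{mass}) then equals $f(\sigma)+f(1-\sigma)+o(1)$, so $\lambda$ is heavy too.

In both cases, a member of $\ell_y$ is close to exactly one member of $\lambda$, and any other $Q$ is close to exactly one member of $\ell$. The claim follows.

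\smallskip{\it Step 2: rows and columns.} Every triangle $x,v,v'$ lies in a large clique. Indeed, take a large clique $Q\ni v,v'$. If $x\notin Q$, choose $y\in Q\cap\G_2(x)$. The unique member of some part that is close to $Q$ contains $x,v,v'$.

For a star $P\ni x$, let $[P]_x$ be the union of the long lines at $x$ that contain $P$. Each edge $xv$ lies in exactly one member of $[P]_x$. To see this, choose $y\in\G(v)\cap\G_2(x)\cap\G_2(P)$, which is possible by Lemma \ref{wt}(ii). Then $[P]_x\cap\cC(x,y)$ is the part containing $P$. Call the members of $[P]_x$ {\it rows} and the other large cliques through $x$ {\it columns}. Counting the common neighbours of an edge, we get
\begin{equation}\label{deg}
s_C+s_T-L(C,T)=S-\alpha\qquad\text{for each row $C$ and column $T$ with }L(C,T)>0.
\end{equation}

\smallskip{\it Step 3: exact sizes.} For $z\in T\setminus C$ we have $n(z,C)=1+L(C,T)$. By Theorem \ref{size} and Lemma \ref{var}(i), we can choose $x$ so that all but $O(r)$ entries $L(C,T)$ equal $\alpha$. Let there be $\rho$ rows and $\rho'$ columns. Call a row or column {\it good} if more than half of its entries equal $\alpha$. All but $O(1)$ are good. By (\ref{deg}), good rows have a common sum $s$, good columns have a common sum $s'$, and $s+s'=S$. The nonzero entries of a row $C$ in good columns equal $\alpha+s_C-s$, and similarly for columns.

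So all row sums are $s+O(1)$. Since $k=\alpha\rho\rho'+O(r)$, we get $s=\alpha\rho'+O(1)$, and likewise $s'=\alpha\rho+O(1)$. If $s_C<s$, then $s_C\le(\alpha-1)\rho'+O(1)$, which is absurd. Hence all row sums are at least $s$, and all column sums are at least $s'$.

Now add up the $\rho_0$ good rows. A good column contributes at most $\alpha\rho_0$, and any other column contributes at most $\alpha\rho_0+O(1)$. So the integer $s$ is at most $\alpha\rho'$, and
$$ss'\le\alpha\rho's'\le\alpha k=\beta\gamma,\qquad s+s'=\beta+\gamma.$$
Therefore $\max(s,s')\ge\max(\beta,\gamma)$. By (K3), after exchanging rows and columns if necessary, $s=\beta\ge\gamma$ and the rows are $r$ Delsarte cliques. By (K3) again, every entry equals $\alpha$. It follows that the rows form $[C]_x$ for each row $C$.

Let $v$ lie in a row $C$. By Lemma \ref{quad}, $|[C]_v|=|[C]_x|=r$. The members of $[C]_v$ partition $\G(v)$, so they are Delsarte. By connectivity, at every vertex there are $r$ rows with sum $\beta$, the columns have sum $\gamma$, and all entries equal $\alpha$.

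\smallskip{\it Step 4: the global geometry.} By (K3), a quad of Delsarte cliques is a partial geometry $pg(\beta,b,\phi)$. Its point graph has an eigenvalue of multiplicity $\beta(\beta+1)b(b+1)/(\phi(\beta+b-\alpha))$. So $\beta+b-\alpha$ divides $b(b+1)(\alpha-b)(\alpha-b+1)$, which forces $\alpha\in\{b-1,b\}$.

Let $\partial(x,w)=i\ge1$. We claim that exactly $[i]$ rows and $[i]$ columns at $x$ meet $\G_{i-1}(w)$, each in $1+\alpha[i-1]$ vertices, and that they cover all neighbours of $x$ within distance $i$ of $w$. This is clear for $i=1$. For $i>1$, let a large clique through $x$ contain $v\in\G_{i-1}(w)$. The claim for $v,w$ shows that the clique has $1+\alpha[i-1]$ such vertices. It also shows that $v$ is the only such vertex lying in both cliques through $xv$. The value of $c_i$ gives the number $[i]$. These rows and columns cover $[i]S-\alpha[i]^2=k-b_i$ neighbours, which proves the claim.

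Since $1+\alpha[i-1]>[i]/2$, the graph on $\G(x)\cap\G_{i-1}(w)$ is connected. Also, adjacent vertices of $\G_i(w)$ have a common neighbour in $\G_{i-1}(w)$. These two facts imply that every cycle decomposes into triangles, by a lemma of Munemasa and Shpectorov (see \cite[Section 2]{GK2}).

Transport the labels ``row'' and ``column'' along an edge so that the two cliques through it keep their labels. This is consistent around triangles by Step 2, and hence around all cycles. So the rows are globally defined Delsarte cliques that contain each edge once. If $\alpha=b$, we are done by (K5).

\smallskip{\it Step 5: the case $\alpha=b-1$.} As in \cite{H}, we verify the axioms in (K6), with the rows as lines. The quads of rows are nets. By Lemma \ref{veblen}, the rows through $x$ form a space $\cS_x\cong PG(D-1,b)$. For an edge $xv$ in a row $C$, define a map $\cS_x\to\cS_v$ as follows. It fixes $C$, and it sends $P\ne C$ to its parallel through $v$ in the net containing $P$ and $C$. We show that these maps are collineations and are consistent around triangles. Consistency is clear for a triangle in a row.

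Fix a column $T$, and call its nonempty intersections with rows and nets {\it $T$-lines} and {\it $T$-planes}. Each $T$-plane is an affine plane of order $b$. For $x\in T$ and a plane $H$ of $\cS_x$, call $\Sigma=T\cap\bigcup H$ a {\it solid}.

A solid arises in this way from each of its vertices $v$. To see this, let $C$ be the row through $xv$, and write $H=\cS_x\cap\cC(x,Q)$ as in Lemma \ref{veblen}. The lines $\ell\ni C$ of $H$ are those with $\ip{\hat Q}{\xi_\ell}\approx b^{-2}$. By (\ref{xi}) at $v$, the union of the corresponding $\ell_v$ is the span of $C$ and $\cS_v\cap\cC(v,Q)$. So this union is a plane. Consequently, two $T$-planes of a solid that meet do so in a $T$-line.

Let $m$ be a $T$-line and let $m'$ be its parallel through $v\notin m$. Let $v'\in T$ lie outside their $T$-plane. The $T$-planes $\langle m,v'\rangle$ and $\langle m',v'\rangle$ meet in a $T$-line. It misses $m$ and $m'$, so it is parallel to both. This gives consistency for triangles in $T$.

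Next let $\pi\ni x$ be a $T$-plane, and let $v\in T\setminus\pi$. In the solid they span, exactly $b+1$ of the $T$-lines through $v$ miss $\pi$, namely the parallels to the $T$-lines of $\pi$ through $x$. The $T$-plane on two of them cannot meet $\pi$, by uniqueness of parallels. So it contains them all, and our maps are collineations.

We can therefore identify all $\cS_x$ with one projective space of {\it directions}. Let $\cS(w,x)$ be the set of directions of the $[i]$ rows through $w\in\G_i(x)$ that meet $\G_{i-1}(x)$. Let $w'\in\G(w)\cap\G_{i+1}(x)$. A net that contains $ww'$ and one of these rows lies within distance $i+1$ of $x$. By induction and counting, $\cS(w',x)$ is the span of $\cS(w,x)$ and the direction of $ww'$. Thus $\cS(w,x)$ is spanned by the directions of any geodesic from $x$ to $w$.

For a flat $H$ of directions put $X(x,H)=\{w:\cS(w,x)\subseteq H\}$. This set is closed under moving along edges with direction in $H$. For an edge within $\G_i(x)$, use a common neighbour in $\G_{i-1}(x)$ and the fact that the directions of a triangle are collinear. So $X(x,H)$ is the component of $x$ for these edges. It is geodesically closed, and hence a subspace.

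Conversely, suppose that a subspace contains two rows $P,C$ through $x$. Taking common neighbours shows that it contains each block of their net that meets $P\setminus\{x\}$, and so the whole net. Hence every subspace is some $X(x,H)$, and its dimension is the rank of $H$. The planes are nets, and $X(x,H)\cap X(x,H')=X(x,H\cap H')$. So the rows form a $D$-net, and $\G$ is a bilinear forms graph by (K6).
\end{proof}

\medskip\noindent{\it Proof of Theorem \ref{main}.}
Propositions \ref{A}, \ref{B} and \ref{C} cover all cases. In case (i), $b$ is the order of the underlying field. \hfill$\square$

\medskip\noindent{\it Proof of Corollary \ref{bil}.}
Here $\alpha=b-1$ and $\beta=b^e-1$. The value of $\alpha$ excludes (ii), (iv) and the Grassmann graphs. In case (iii), an even power and an odd power of $\sqrt b$, both at least $b^{D-1}$, would differ by $O(1)$. This is impossible for large $D_0$. \hfill$\square$

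\section{Remarks}\label{rem}

\begin{note}
Cases (ii)--(iv) cannot be replaced by uniqueness statements. The Ustimenko graphs and the quadratic forms graphs \cite{BCN}, together with the graphs of \cite{QXGK}, give nonisomorphic examples with the arrays of the half dual polar and alternating forms graphs. The twisted Grassmann graphs \cite{DK} do the same in case (iv).
\end{note}

\begin{note}
In cases (iii) and (iv) the parameter $\beta$ has order $b^D$, and we have determined it only up to the stated errors. We expect that $\beta=q^m-1$ and $\beta=b[D+1]$ respectively, but we have not proved this. The constants $D_0$ and $K$ are effective, although we have not computed them.
\end{note}

\begin{note}
The hypothesis $\alpha\ne0$ supplies cliques of size $\gg r$. The argument gives no information when $\alpha=0$, which is the case of the dual polar graphs.
\end{note}

\begin{note}
Lemma \ref{cover} is a form of the Bose--Laskar argument, and the vectors $\hat C$ play the role of Hoffman's fat vertices. These two ideas were combined for local graphs in \cite{KGLY}. Our quads extend the strongly regular subgraphs that \cite{LK1} finds in geometric graphs. Bounding $\alpha$ through the integrality of intersection numbers is an idea of Koolen and coauthors; see the references in \cite{LK1}.
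\end{note}

\end{document}
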